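\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\newtheorem{exm}[defn]{Example}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\PP{{\mathbb P}}
\def\m{{\mathfrak m}}\def\n{{\mathfrak n}}\def\f{{\mathfrak f}}
\def\g{{\mathfrak g}}\def\p{{\mathfrak p}}
\def\dl{\langle\!\langle}\def\dr{\rangle\!\rangle}

\title[Integral forms in Lagrangian Floer theory]{Integral forms in Lagrangian Floer theory:\\ spheres of Chern number zero and minus one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Fukaya, Oh, Ohta and Ono proved that the rational filtered $A_\infty$ algebra of a Lagrangian submanifold is defined over $\Z$ when the ambient manifold is spherically positive. We prove this in the presence of spheres of Chern number zero, provided no disc has negative Maslov index. This covers all symplectic six-manifolds and all Maslov zero Lagrangian submanifolds of Calabi--Yau manifolds. We then show that the statement is false in every dimension $2n\ge8$, even after inverting finitely many primes. The basic counterexample is a Lagrangian sphere in a projective fourfold.
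\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We ask when the filtered $A_\infty$ algebra of a Lagrangian submanifold, constructed over $\Q$ in \cite{book}, is defined over $\Z$. Throughout, $(M,\omega)$ is a closed symplectic manifold of dimension $2n$, and $L$ is a closed connected relatively spin Lagrangian submanifold. For a ring $R$ let
\[
\Lambda^R=\Big\{\sum a_iT^{E_i}e^{\mu_i}\ \Big|\ a_i\in R,\ \mu_i\in\Z,\ 0\le E_i\to\infty\Big\}
\]
be the universal Novikov ring. We write $A(L)$ for the unital filtered $A_\infty$ algebra on $H^*(L;\Lambda^\Q)$ of \cite[Theorem A]{book}. All filtered algebras are gapped.

\begin{defn}
Let $R\subset\Q$ be a subring. An \emph{$R$-form} of $A(L)$ is a unital filtered $A_\infty$ algebra on $\overline C\otimes\Lambda^R$ which becomes unitally isomorphic to $A(L)$ over $\Lambda^\Q$. Here $\overline C$ is a finitely generated graded free $R$-module with zero differential.
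\end{defn}

The main theorem of Fukaya--Oh--Ohta--Ono \cite[Theorem 1.1]{sp} assumes that $M$ is spherically positive: some compatible $J$ has no nonconstant sphere with $c_1\le0$. It constructs an algebra over $\Z$, and its part (4) shows that this is a $\Z$-form of $A(L)$ when $H^*(L;\Z)$ is torsion free. Their method does not allow spheres with $c_1=0$; see \cite[Remark 12.7]{sp}. We allow them under the following condition.

\begin{defn}
A compatible almost complex structure $J$ is \emph{nonnegative for $L$} if $c_1\ge0$ on every $J$-holomorphic sphere and $\mu_L\ge0$ on every $J$-holomorphic disc with boundary on $L$.
\end{defn}

\begin{exm}\label{ex}
(1) If $c_1$ vanishes on $\pi_2(M)$ and $\mu_L$ vanishes on $\pi_2(M,L)$, every $J$ is nonnegative.

(2) If $n=3$, a generic $J$ is nonnegative for any given $L$. The same holds if $n=4$ and $M$ is semipositive. Indeed, simple spheres and discs move in dimensions $2n-6+2c_1$ and $n-3+\mu_L$, the index $\mu_L$ is even, and every disc decomposes into simple ones \cite{La}.
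\end{exm}

\begin{theorem}\label{A}
Let $n\ge3$ and let $J$ be nonnegative for $L$.
\begin{enumerate}
\item The smooth singular chain complex of $L$ over $\Lambda^\Z$ carries a filtered $A_\infty$ structure $\n^J$ which becomes homotopy equivalent to $A(L)$ over $\Lambda^\Q$.
\item Up to isomorphism over $\Z$ to every finite order, $\n^J$ depends only on the path component of $J$ in the set of nonnegative structures.
\item If $H^*(L;\Z)$ is torsion free, $\n^J$ induces a $\Z$-form of $A(L)$ on $H^*(L;\Lambda^\Z)$.
\end{enumerate}
\end{theorem}

The order in (2) is defined in Section \ref{review}. One would like to drop the hypothesis on $J$ altogether, or at least to do so after inverting finitely many primes. Both statements are false. Let $\Z_{(p)}$ be the localization of $\Z$ at a prime $p$.

\begin{theorem}\label{B}
\begin{enumerate}
\item There is a smooth projective fourfold $M$ with a Lagrangian sphere $L$ such that $A(L)$ has no $\Z_{(p)}$-form for any prime $p\equiv2\pmod3$. In particular it has no $\Z[1/N]$-form for any $N$. The same holds for $L\times T^k\subset M\times T^{2k}$ for every $k$.
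\item For every odd prime $p$ there is a Lagrangian sphere $L\cong S^{p+3}$ in a smooth projective variety such that $A(L)$ has no $\Z_{(p)}$-form.
\end{enumerate}
\end{theorem}

Manifolds of dimension at most four are spherically positive \cite[Section 1]{sp}. Together with Example \ref{ex} we obtain the exact range of dimensions.

\begin{cor}
The algebra $A(L)$ has a $\Z$-form for all pairs $(M^{2n},L)$ with $H^*(L;\Z)$ torsion free if and only if $n\le3$.
\end{cor}

\begin{rem}
Theorem \ref{A} does not contain \cite[Theorem 1.1]{sp}, which allows discs of negative index and also treats $\Z_2$ coefficients without orientations. We do not settle the case where spheres with $c_1=0$ and discs of negative index occur together. For generic $J$ in a semipositive manifold this requires $2n\ge10$.
\end{rem}

The closest later work is that of Rabah \cite{R1,R2}. Using the perturbations proposed by Fukaya--Ono \cite{FO} and developed by Bai--Xu \cite{BX}, he constructs integral algebras and bimodules in every closed symplectic manifold. So the point of Theorem \ref{A} is not the existence of some integral algebra but its agreement with $A(L)$, which to our knowledge was not known in this range. Theorem \ref{B} shows that such agreement cannot hold in general, for his construction or any other on a finitely generated free complex (Remark \ref{any}). Perutz--Sheridan \cite{PS} construct an integral category for exact Lagrangian submanifolds in a divisor complement, by classical transversality.

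The proof of Theorem \ref{A} keeps the multisections of \cite{book}. The denominators they create are supported near the evaluation image of the discs with a sphere bubble. This image has small dimension, so the denominators can be removed by a gauge transformation. The algebraic part is in Sections \ref{statement}--\ref{proof}. The dimension estimate in Section \ref{dim} uses Lazzarini's decomposition \cite{La}, in the manner of Biran--Cornea \cite{BC}. Section \ref{overZ} completes the proof.

For Theorem \ref{B} we express the curvature $\m_0$ by closed Gromov--Witten invariants (Section \ref{curv}) and compute their denominators with the mirror theorem (Sections \ref{quadric}--\ref{denom}). It is known that spheres with $c_1<0$ affect closed invariants; see Gathmann \cite{Ga} and Lee--Lin--Wang \cite{LLW}. Our examples are quadrics in variants of the local models of \cite{LLW}. Using monodromy to control primitive insertions is also a known device; see \cite{Hu}.

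\section{Filtered $A_\infty$ structures on singular chains: review}\label{review}

Let $S$ be the smooth singular chain complex of $L$ over $\Z$, graded by codimension. As in \cite[Remark 13.5]{sp} we use the whole complex. We record a class of discs by $\beta=(\omega(\beta),\mu(\beta))$, and fix a discrete monoid $\mathfrak G\subset\R_{\ge0}\times2\Z$ containing the classes that occur. Let $\hbar$ be a positive lower bound for $\omega$ on $\mathfrak G\setminus0$. For an index $a=(k,\beta)\ne(0,0)$ put
\[
|a|=k-1+3\omega(\beta)/\hbar,\qquad d_a=n+\mu(\beta)+k-2 .
\]
The \emph{weight} $|a|$ is additive under composition of operations. It is $0$ for $(1,0)$, it is $1$ for $(2,0)$, and otherwise it is at least $2$. Only finitely many indices have weight at most $N$.

A \emph{structure of order $N$} is a family of maps $\m_a:S^{\otimes k}\to S\otimes\Q$, $|a|\le N$, of degree $n-d_a$. We require $\m_{(1,0)}=\pm\partial$ and the $A_\infty$ relations of weight at most $N$. A \emph{gauge transformation} is a family $\g_a$ of degree $n-d_a-1$ with $\g_{(1,0)}=\mathrm{id}$. Gauge transformations compose as $A_\infty$ homomorphisms. They form a group which acts on structures. A family is \emph{integral} if it takes values in $S$. We allow $N=\infty$, and use the same words for other complexes. ``Isomorphic to order $N$'' means related by a gauge transformation of order $N$.

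Let $D$ be the differential on $\mathrm{Hom}(S^{\otimes k},S\otimes\Q)$. For $|a|>0$ and $\m'=\g_*\m$ we have
\begin{equation}\label{rel}
D\m_a=(\cdots),\qquad \pm D\g_a=\m_a-\m'_a+(\cdots),
\end{equation}
where $(\cdots)$ denotes a signed sum of composites of components of smaller weight.

We use the following results of \cite[Section 7.2]{book}, which are reviewed in \cite[Section 13]{sp}.
\begin{enumerate}
\item[(F1)] For each $J$ and $N$ there are compatible transversal multisections, arbitrarily close to the Kuranishi maps, on the spaces $\mathcal M_{k+1}(\beta;P_1,\dots,P_k)$. Their zero sets are triangulated. The weighted sums of top simplices, pushed forward by $ev_0$, form a structure $\m$ of order $N$.
\item[(F2)] Given a path $\mathbf J=(J_t)$ and sufficiently small such multisections at its ends, the moduli spaces with time allocation give in the same way a gauge transformation $\f$ between the two structures.
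\item[(F3)] Each structure in (F1) is gauge equivalent to the truncation of a structure of infinite order whose canonical model is $A(L)$.
\end{enumerate}

\section{Statement of the main technical result}\label{statement}

We regard a subset of $L^{k+1}$ as a relation with output $y_0$ and inputs $y_1,\dots,y_k$. Relations compose as operations do.

\begin{defn}
A \emph{support system} is a family of compact sets $B_a\subset Y_a\subset L^{k+1}$, $|a|\le N$, with the following properties. The set $Y_{(1,0)}$ is the diagonal and $B_{(1,0)}$ is empty. Any composite of $Y_{a'}$ and $Y_{a''}$ lies in $Y_a$, where $a$ is the index of the composite. It lies in $B_a$ if either factor is replaced by the corresponding $B$.
\end{defn}

A multilinear map $\phi$ on chains is \emph{carried by} $W\subset L^{k+1}$ if, for all simplices $P_i$, the chain $\phi(P_1,\dots,P_k)$ is supported in
\[
\{y_0\mid (y_0,\dots,y_k)\in W\text{ for some points $y_i$ in the image of $P_i$}\}.
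\]
Write $W^\epsilon$ for the open $\epsilon$-neighborhood of $W$.

In this section and the next, all maps depend on a parameter $\nu\to\infty$, which we omit, and all assertions hold for large $\nu$. We say that $\phi$ is \emph{carried near} $W$ if it is carried by $W^{\epsilon_\nu}$ for some $\epsilon_\nu\to0$.

\begin{defn}
A family $(\phi_a)$ is \emph{negligible} if each $\phi_a$ is carried near $B_a$. It is \emph{controlled} if it is the sum of a negligible family and an integral family with components carried near the $Y_a$.
\end{defn}

By compactness, a composite of maps carried near compact sets is carried near the composite relation. So controlled families are closed under sums and composition, and the negligible ones form a $\Q$-linear ideal among them. In particular controlled gauge transformations form a group which preserves controlled structures.

Dimension means covering dimension, and the empty set has dimension $-\infty$.

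\begin{theorem}\label{tech}
Fix a support system.
\begin{enumerate}
\item Suppose $\dim B_a<d_a$ for all $a$. For every controlled structure $\m$ there is a controlled gauge transformation $\g$ such that $\g_*\m$ is integral.
\item Suppose $\dim B_a\le d_a$ for all $a$. If two controlled integral structures are related by a controlled gauge transformation, they are related by an integral one.
\end{enumerate}
\end{theorem}

\section{Removal of denominators: proof of Theorem \ref{tech}}\label{proof}

\begin{lem}\label{null}
Let $B\subset L^{k+1}$ be compact with $\dim B<d$. Let $\phi:S^{\otimes k}\to S\otimes\Q/\Z$ have degree $n-d$, satisfy $D\phi=0$, and be carried near $B$. Then $\phi=D\eta$ with $\eta$ carried near $B$.
\end{lem}

\begin{proof}
Choose smooth triangulations of $L$ with mesh tending to zero as $\nu\to\infty$, and let $\iota:C\to S$ be the inclusion of simplicial chains. Subdivision and acyclic carriers give a chain map $\pi:S\to C$ and a homotopy from $\iota\pi$ to the identity, both carried near the diagonal. Hence, with $\psi=\pi\phi\iota^{\otimes k}$, the difference $\phi-\iota\psi\pi^{\otimes k}$ is $D$ of a map carried near $B$.

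Give $L^{k+1}$ the product cell structure formed by the triangulation in the output factor and the dual cells in the input factors. Since $L$ is oriented, $\mathrm{Hom}(C^{\otimes k},C\otimes\Q/\Z)$ is its cellular chain complex with coefficients in $\Q/\Z$. Under this identification $\psi$ is a $d$-cycle supported in $B^{\epsilon_\nu}$, for some $\epsilon_\nu\to0$.

Fix $\theta>0$. Cover $B$ by small open sets of $L^{k+1}$ with nerve of dimension less than $d$. For small $\epsilon$, the inclusion $B^\epsilon\to B^\theta$ factors through this nerve up to homotopy. So it is zero on $H_d$, and $\psi$ bounds in $B^\theta$ for large $\nu$. It then bounds a cellular chain $\zeta$ in the smallest subcomplex containing $B^\theta$. Let $\theta$ tend to zero slowly with $\nu$. Then $\iota\zeta\pi^{\otimes k}$ is carried near $B$, and its differential is $\iota\psi\pi^{\otimes k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}]
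(1) Suppose that the components of $\m$ of weight less than $w$ are integral, and let $|a|=w$. By \eqref{rel}, the reduction of $\m_a$ modulo $\Z$ is $D$-closed. It is carried near $B_a$ because $\m$ is controlled. Apply Lemma \ref{null} with $d=d_a$, and lift the primitive to a rational map $\eta_a$, lifting zero coefficients to zero. Then $\eta_a$ is carried near $B_a$, and $\m_a-D\eta_a$ is integral.

The gauge transformation with components $\pm\eta_a$ in weight $w$, and no others of positive weight, is controlled. By \eqref{rel} it makes $\m$ integral in weight $w$ and changes nothing in lower weight. Finitely many steps prove (1).

(2) Let $\n'=\f_*\n$ with $\n,\n'$ integral and all three controlled. Suppose that $\f$ is integral below weight $w$. For $|a|=w$, \eqref{rel} shows that $D\f_a$ is integral. Lemma \ref{null} with $d=d_a+1$ gives a negligible $\eta$ of weight $w$ such that $\f_a-D\eta_a$ is integral.

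Regard $\n$ and $\eta$ as coderivations of the bar coalgebra. Then $X=[\n,\eta]$ commutes with $\n$ and is negligible. Its components have weight at least $w$, and those of weight $w$ are $\pm D\eta_a$. So $\exp(\pm X)$ is a controlled automorphism of $\n$. With the appropriate sign, $\f\circ\exp(\pm X)$ is integral through weight $w$. Induction proves (2).
\end{proof}

\section{Estimate of the dimension of the locus of sphere bubbles}\label{dim}

Let $\mathbf J=(J_t)_{t\in[0,1]}$ be a path of compatible structures. Consider the stable discs of index $a$ in which each disc component, together with the spheres rooted on it, is $J_t$-holomorphic for its own value of $t$. We impose no order on these times. Let $Y_a(\mathbf J)$ be the image of this space under $ev=(ev_0,\dots,ev_k)$. Let $B_a(\mathbf J)$ be the image of the stable discs with a nonconstant sphere component. For $a=(1,0)$ take the diagonal and the empty set.

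Gromov compactness and joining of discs at boundary points show that this is a support system. For a constant path we write $Y_a(J)$ and $B_a(J)$.

\begin{prop}\label{dimprop}
Let $n\ge3$. Let $\mathcal U$ be an open set of compatible structures which have no sphere or disc of negative index and area at most $(N+1)\hbar$. Then for $|a|\le N$,
\[
\dim B_a(J)\le d_a-2,\qquad \dim B_a(\mathbf J)\le d_a
\]
for generic $J\in\mathcal U$ and for generic paths $\mathbf J$ in $\mathcal U$ with free ends.
\end{prop}

\begin{proof}
We use two standard facts.

First, for a nonconstant disc $u$ there are simple discs $v_i$ and integers $m_i\ge1$ such that $u(D^2)=\bigcup v_i(D^2)$ and $[u]=\sum m_i[v_i]$ \cite{La}.

Second, consider finitely many simple curves, each having an open set of injective points whose image misses the other curves with the same time. Their universal moduli space is a manifold. Evaluation at distinct points of one curve is a submersion, even with the other curves fixed. This is the argument of \cite[Sections 3.2 and 3.4]{MS}: an element of the cokernel vanishes on that open set, and hence everywhere. Generically, the corresponding constrained moduli spaces therefore have the expected dimension.

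Requiring one more point of a simple sphere to lie on $L$ lowers the dimension by $n-2\ge1$. So generically each simple sphere meets $L$ in a finite set. It therefore contains no nonconstant disc. By the local theory of intersections \cite[Appendix E]{MS}, it meets each disc with the same time in a countable set.

Take a stable disc contributing to $B_a$. Choose a nonconstant sphere component whose image meets the image of the disc components, and let $w$ be the underlying simple sphere. Decompose the nonconstant disc components into simple discs. For each time, keep a minimal subcollection with the same union of images. Call the remaining discs $v_1,\dots,v_\ell$. By minimality and the previous paragraph, the second fact applies to $v_1,\dots,v_\ell,w$. By the assumption on $\mathcal U$,
\[
\sum\mu(v_i)+2c_1(w)\le\mu(\beta).
\]

Suppose $\ell\ge1$. The union of the discs is connected, so we may number them so that each $v_i$ with $i>1$ meets an earlier one. Record one such intersection for each $i>1$, and one intersection of $w$ with a disc. For each marked point, record a point of some $v_i$ with the same image. The contributions to the dimension, for fixed times, are as follows.
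\begin{itemize}
\item The disc $v_1$ contributes $n-3+\mu(v_1)$.
\item An intersection contributes $2-n$, $3-2n$ or $4-2n$, according as two, one or none of its points are boundary points. So each later disc, with its intersection, contributes at most $\mu(v_i)-1$.
\item The sphere, with its intersection, contributes at most $2c_1(w)-2$.
\item A marked point on the boundary contributes $1$. An interior one must map to $L$ and contributes $2-n$. If it repeats a point of that curve which is already constrained, we add neither a parameter nor a constraint.
\end{itemize}
We regard each intersection as a constraint on the later curve. Then the constraints on each curve are imposed at distinct points and depend only on earlier curves. So they are transversal. The total is at most
\[
n-3+\mu(\beta)-(\ell-1)-2+(k+1)=d_a-2-(\ell-1).
\]
For a path there are at most $\ell+1$ further time parameters, and the total is at most $d_a$.

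If $\ell=0$, all marked points map to one point of $L$ on $w$. The dimension is at most $n-4+2c_1(w)\le d_a-2$, and one more for a path.

Thus $B_a$ is covered by countably many smooth images of manifolds of the stated dimension. This bounds its Hausdorff dimension, and hence its covering dimension.
\end{proof}

\section{Filtered $A_\infty$ algebra over $\Z$: proof of Theorem \ref{A}}\label{overZ}

\subsection{Choice of multisections}

\begin{lem}\label{multi}
There are sequences of multisections in {\rm(F1)}, converging to the Kuranishi maps, for which $\m$ is controlled by $(Y(J),B(J))$. Given such sequences at the ends of a path $\mathbf J$, the transformation $\f$ in {\rm(F2)} can be chosen controlled by $(Y(\mathbf J),B(\mathbf J))$.
\end{lem}

\begin{proof}
A stable disc with a boundary marked point and no sphere component has no automorphism. So, given $\epsilon>0$, there are neighborhoods of the moduli spaces in their Kuranishi charts with two properties: $ev$ maps them into $Y_a^\epsilon$, and it maps their points of nontrivial isotropy into $B_a^\epsilon$. The charts of $\mathcal M_{k+1}(\beta;P_1,\dots,P_k)$ are fiber products of these with the $P_i$, so this is uniform in the $P_i$. We take multisections whose zeros lie in these neighborhoods.

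By downward induction on the weight, choose arbitrarily small numbers $\epsilon_a$, and then $\epsilon<\min\epsilon_a$, with the following property. Each composite of $B_{a'}^{\epsilon_{a'}}$ and $Y_{a''}^\epsilon$, in either order and with both weights positive, lies in $B_a^{\epsilon_a}$. Add one requirement to the induction in (F1):
\begin{quote}
$(*)$ The multisection is single valued outside a closed subset of the open set $O=ev^{-1}(B_a^{\epsilon_a})$.
\end{quote}

At each step of that induction the multisection is prescribed on the boundary by earlier steps. On a face coming from $\partial P_i$, $(*)$ holds by induction. On a face where the disc splits in two, the multisection is built from those of the two factors and is single valued where both are. There $(*)$ holds by the choice of the $\epsilon_a$.

Extend over a collar and interpolate with the Kuranishi map. Since $O$ is open, this can be done keeping $(*)$. Now make the extension transversal, without changing it on the boundary. Near the zeros outside $O$ the isotropy is trivial, so a single valued perturbation suffices there. Then use the relative transversality theorem for multisections inside $O$. This preserves $(*)$.

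The weight of a top simplex of the zero set is constant on its interior. It is $\pm1$ where the section is single valued and the isotropy is trivial. So every simplex of nonintegral weight lies in the closure of $O$. Hence $\m_a$ is the sum of an integral map carried by $Y_a^\epsilon$ and a map carried by $B_a^{2\epsilon_a}$. Letting all these numbers tend to zero proves the first claim.

The spaces in (F2) have the same description of isotropy, and their boundary faces are fiber products of spaces of lower weight and the spaces at the two ends. Their evaluation images lie in the sets $Y_a(\mathbf J)$, and those of their nonfree loci lie in $B_a(\mathbf J)$. The same induction, with $(*)$ imposed for these sets, proves the second claim.
\end{proof}

\subsection{Structures of finite order}

Let $J$ be nonnegative, and let $\mathfrak G$ be generated by its discs and spheres. By Gromov compactness, $J$ has a path connected neighborhood $\mathcal U_N$ as in Proposition \ref{dimprop} in which all curves of area at most $(N+1)\hbar$ have class in $\mathfrak G$. Call $J'\in\mathcal U_N$ \emph{regular} if $\dim B_a(J')<d_a$ for $|a|\le N$.

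For regular $J'$, Lemma \ref{multi} and Theorem \ref{tech}(1) give a sequence of controlled integral structures $\g_*\m$. Let $\g'_*\m'$ be a second such sequence. The constant path gives a controlled $\f$ from $\m$ to $\m'$. Apply Theorem \ref{tech}(2) to $\g'\f\g^{-1}$. It shows that the two sequences are integrally gauge equivalent for large $\nu$. Comparing a sequence with its shift, we see that its integral gauge class is eventually constant. This class is independent of the choices. We denote it by $[J']_N$.

We claim that it is independent of $J'$. If a path with regular ends satisfies $\dim B_a(\mathbf J)\le d_a$, the same argument shows that its ends have the same class. By Proposition \ref{dimprop}, any path can be approximated by such paths. It therefore suffices to show that the class is locally constant among regular structures.

Let $J^\nu\to J'$ be regular, and join $J'$ to $J^\nu$ by paths $\mathbf J^\nu$ converging to the constant path. For each $\nu$ choose representatives of $[J']_N$ and $[J^\nu]_N$ as above, and a transformation between them from Lemma \ref{multi}. Take them so far out in their sequences that all neighborhoods involved have radius less than $1/\nu$. By Gromov compactness, $Y_a(\mathbf J^\nu)$ and $B_a(\mathbf J^\nu)$ lie in shrinking neighborhoods of $Y_a(J')$ and $B_a(J')$. So the resulting sequence is controlled by the support system of $J'$. Theorem \ref{tech}(2) gives $[J^\nu]_N=[J']_N$ for large $\nu$, which proves the claim.

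Write $[J]_N$ for the common class. Choosing $\mathfrak G$ and $\mathcal U_N$ for a whole path of nonnegative structures shows that $[J]_N$ is constant along that path.

\subsection{Passage to infinite order}

The class $[J]_{N+1}$ truncates to $[J]_N$, and every gauge transformation of order $N$ extends to order $N+1$. So we can choose representatives which extend one another. They define $\n^J$, and Theorem \ref{A}(2) follows.

By (F2) and (F3), the rational canonical model of $\n^J$ is gauge equivalent to $A(L)$ to every finite order. The next lemma therefore proves Theorem \ref{A}(1). It is a variant of \cite[Lemma 7.2.177]{book}.

\begin{lem}
Two structures on a finite dimensional graded $\Q$-vector space which are gauge equivalent to every finite order are gauge equivalent.
\end{lem}

\begin{proof}
The set $I_N$ of equivalences of order $N$ is a torsor under $\exp\mathfrak a_N$. Here $\mathfrak a_N$ is the finite dimensional nilpotent Lie algebra of infinitesimal gauge automorphisms of the first structure. For fixed $N$, the images of $\mathfrak a_{N'}$ in $\mathfrak a_N$ stabilize as $N'\to\infty$. The images of $I_{N'}$ in $I_N$ are nested nonempty cosets of the corresponding subgroups, so they stabilize too. By the Mittag-Leffler condition, $\varprojlim I_N\neq\emptyset$.
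\end{proof}

\subsection{Units}

\begin{lem}\label{unit}
Let $\n$ be a structure of infinite order on a graded free $R$-module, with $\n_{(1,0)}=0$ and with unital product $\n_{(2,0)}$. Then $\n$ is gauge equivalent over $R$ to a unital structure. If two such unital structures are gauge equivalent over $\Q$, they are unitally gauge equivalent over $\Q$.
\end{lem}

\begin{proof}
Let $b$ be the Hochschild differential of the product. A cochain is \emph{normalized} if it vanishes whenever an argument is the unit. Normalized cochains are closed under composition, and they form a quasi-isomorphic subcomplex. A structure is unital when all components other than the product are normalized.

Suppose this holds below weight $w$, and let $|a|=w$. The relation of weight $w+1$ shows that $b\n_a$ is normalized. So $\n_a-b\eta_a$ is normalized for some $\eta_a$ of weight $w-1$. The gauge transformation with components $\pm\eta_a$ normalizes $\n$ in weight $w$ and does not change lower weights.

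Similarly, let $\f$ be an equivalence between unital structures whose components of positive weight less than $w$ are normalized. For $|a|=w$ the cochain $b\f_a$ is normalized, so $\f_a-b\eta_a$ is normalized for some $\eta_a$. Composing $\f$ with $\exp(\pm[\n,\eta])$ normalizes it in weight $w$. Both inductions converge because the weights tend to infinity.
\end{proof}

If $H^*(L;\Z)$ is torsion free, $\n^J$ transfers to it over $\Z$ by \cite[Lemma 14.1]{sp}. The product is the cup product, since this holds over $\Q$. Lemma \ref{unit} now proves Theorem \ref{A}(3). \qed

\section{Curvature and closed Gromov--Witten invariants}\label{curv}

Let $L$ be spin, and put $\delta=PD[L]\in H^n(M)$. With dual bases $\phi_\alpha,\phi^\alpha$ of $H^*(M;\Q)$, define
\[
GW(L)=\sum_{A\ne0}\sum_\alpha\langle\delta,\phi_\alpha\rangle_A\,\phi^\alpha\,T^{\omega(A)}e^{c_1(A)} .
\]
All Gromov--Witten invariants have genus zero. For projective $M$ we use the agreement of the symplectic and algebraic invariants \cite{LT,Si}.

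We need the operator $\p=(\p_k)$ from the cyclic bar complex of $A(L)$ to $H^*(M;\Lambda^\Q)$. See \cite[Theorem 3.8.9]{book}, its version on cohomology \cite[Theorem 12.23]{survey}, and the correction concerning units in \cite[Section 15.4]{sp}. Let $\widehat d$ be the bar differential and $i_!$ the Gysin map. Then:
\begin{enumerate}
\item[(P1)] $\p_1\equiv i_!$ modulo terms of positive energy.
\item[(P2)] $\p(\widehat d\mathbf x)=0$ for cyclic tensors $\mathbf x$ of positive length, and $\p_1(\m_0(1))+GW(L)=0$.
\item[(P3)] $\p_1(\mathbf 1)=\delta$, and for $k\ge2$ the operator $\p_k$ vanishes on cyclic tensors containing the unit $\mathbf 1$.
\end{enumerate}

\begin{prop}\label{obs}
Suppose that $i_!$ is injective over $\Q$ and that $GW(L)=\lambda\delta$ with $\lambda\in\Lambda^\Q$. If $A(L)$ has an $R$-form, then $\lambda\in\Lambda^R$.
\end{prop}

\begin{proof}
Let $\f$ be a unital isomorphism from the form $(C,\n)$ to $A(L)$. Put $b=\f_0(1)$ and $e^b=\sum b^{\otimes k}$. The homomorphism equation gives
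\[
x:=\sum_k\m_k(b,\dots,b)=\f_1(\n_0(1)).
\]
Define $\p_b(y)=\p(e^b\otimes y\otimes e^b)$. It is injective by (P1), and $\p_b(\mathbf 1)=\delta$ by (P3). Since $\widehat de^b=e^b\otimes x\otimes e^b$, (P2) gives $\p_b(x)=-\lambda\delta$. Therefore $x=-\lambda\mathbf 1$, and so $\n_0(1)=-\lambda\mathbf 1$.

The unit is a primitive vector of $\overline C$, because it acts as the identity. Hence $\lambda\in\Lambda^R$.
\end{proof}

For an even dimensional sphere $b=0$, and only $\p_1$ is used.

\section{Lagrangian spheres in quadric bundles}\label{quadric}

\subsection{Construction}

Fix $r\ge1$ and an even $s\ge2$, and put $c=r+s$ and $n=2r+s$. Let $X\to\PP^r$ be the bundle of lines in $\mathcal O^{\oplus s}\oplus\mathcal O(-1)^{\oplus(r+2)}$. It is toric, with homogeneous coordinates
\[
t_0,\dots,t_r;\qquad u_1,\dots,u_s;\qquad y_1,\dots,y_{r+2}
\]
of divisor classes $F$, $H$ and $V=H-F$ respectively. We have $F^{r+1}=H^sV^{r+2}=0$. The classes $H$ and $F$ are nef, and $H+F$ is ample. The sections $u_i$ and $t_ay_i$ of $H$ define a map $\varphi$ to a projective space. It is an embedding off $\{y=0\}=\PP^r\times\PP^{s-1}$, and it projects this locus to $\PP^{s-1}$.

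Choose a real point $o\in X$ with $y\ne0$, and a real quadric whose real locus is a small round sphere centered at $\varphi(o)$. This sphere meets $\varphi(X(\R))$ transversally in an $n$-sphere. Perturb the quadric slightly to a general real one, and let $M$ be its preimage in $X$. By Bertini's theorem $M$ is smooth and connected, and $L=M(\R)\cong S^n$. The sum $\omega$ of the pullbacks of the two Fubini--Study forms is K\"ahler, of class $H+F$. Conjugation reverses its sign, so $L$ is Lagrangian.

The general fiber of $M\to\PP^r$ is a smooth quadric of dimension $c$, and
\[
c_1(M)=cH-F,\qquad \int_MF^rH^c=2,\qquad H\delta=F\delta=0,\qquad(\delta,\delta)=\pm2 .
\]
The map $\varphi|_M$ is semismall: its nontrivial fibers have dimension $r$ and lie over a set of dimension $s-2$. By the hard Lefschetz theorem for semismall maps \cite{dCM},
\begin{equation}\label{HL}
H\cup{}:H^{2r}(M;\Q)\to H^{2r+2}(M;\Q)\quad\text{is injective.}
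\end{equation}

A curve class has degree $(j,d)$ if it pairs to $j$ with $H$ and to $d$ with $F$. We sum invariants over all classes of a given degree and weight them by $q_1^jq_2^d$.

The Dehn twist along $L$ acts on cohomology by the reflection $\sigma$ in $\delta$. It fixes $H$ and $F$ and preserves Gromov--Witten invariants. So $GW(L)$ is anti-invariant and is a multiple of $\delta$. By the dimension axiom,
\begin{equation}\label{lambda}
GW(L)=\lambda\delta,\qquad\lambda=\sum_{j\ge1}\lambda_jT^{(c+1)j-1}e,\qquad\lambda_j=\frac{\langle\delta,\delta\rangle_{j,\,cj-1}}{(\delta,\delta)} .
\end{equation}
The map $i_!$ is injective, so Proposition \ref{obs} applies. It remains to find denominators in the $\lambda_j$.

\subsection{The mirror theorem}

Put $I=\sum_{j,d\ge0}q_1^jq_2^dI_{j,d}(z)$, where
\[
I_{j,d}(z)=\frac{\prod_{k=1}^{2j}(2H+kz)}{\prod_{k=1}^d(F+kz)^{r+1}\prod_{k=1}^j(H+kz)^s}
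\left(\frac{\prod_{k\le0}(V+kz)}{\prod_{k\le j-d}(V+kz)}\right)^{r+2}.
\]
The bundle $\mathcal O(2H)$ is convex, so $-zI(-z)$ lies on Givental's Lagrangian cone of $M$ \cite[Section 5]{CCIT}. This theorem does not require $c_1(M)$ to be nef.

Let $\mathbf t(z)$ be the polynomial part of $z-zI(-z)$. Write $\dl\cdots\dr_{\mathbf t}$ for the sum of invariants with $k\ge0$ further insertions of $\mathbf t(\psi)$, weighted by $1/k!$. For an even class $\tau$ put
\[
\mathcal S_\tau(z)\gamma=\gamma+\sum_\alpha\Big\langle\!\!\Big\langle\gamma,\frac{\phi_\alpha}{z-\psi}\Big\rangle\!\!\Big\rangle_\tau\phi^\alpha .
\]
We use the following consequences of the structure of the cone \cite{Gi}. There are unique series $\tau(q)$ and $w(q,z)$, with $\tau\equiv0$ and $w\equiv1$ modulo $(q_1,q_2)$ and with the coefficients of $w$ polynomial in $z$, such that
\begin{equation}\label{cone}
I=\mathcal S_\tau w,\qquad\dl\gamma,\gamma'\dr_{\mathbf t}=\dl\gamma,\gamma'\dr_\tau .
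\end{equation}
The second identity expresses the equality of the tangent spaces at $\mathbf t$ and $\tau$. Put $\vartheta_i=q_i\partial_{q_i}$, $D_1=H+z\vartheta_1$ and $D_2=F+z\vartheta_2$. The divisor equation and the topological recursion relation give
\begin{equation}\label{qde}
D_i\circ\mathcal S_\tau=\mathcal S_\tau\circ(z\vartheta_i+v_i*_\tau),\qquad v_1=H+\vartheta_1\tau,\quad v_2=F+\vartheta_2\tau .
\end{equation}

\begin{lem}\label{vanish}
The series $\Phi=\dl\delta,\delta\dr_{\mathbf t}/(\delta,\delta)$ has no term divisible by $q_1$.
\end{lem}

\begin{proof}
By uniqueness, $\sigma$ fixes $\tau$ and $w$. If $\gamma$ is an even class fixed by $\sigma$, then $\gamma*_\tau\delta$ is anti-invariant. So it equals $\chi(\gamma)\delta$, and $\chi$ is multiplicative. By \eqref{cone} and the divisor equation, $\chi(v_1)=\vartheta_1\Phi=:h$ and $\chi(v_2)=\vartheta_2\Phi=:f$.

The formula for $I_{j,d}$ and the relation $H^sV^{r+2}=0$ give
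\[
\big(D_1^s(D_1-D_2)^{r+2}-q_1(2D_1+z)(2D_1+2z)\big)I=0 .
\]
Substitute $I=\mathcal S_\tau w$, use \eqref{qde}, cancel $\mathcal S_\tau$, put $z=0$, and apply $\chi$. Since $\chi(w(q,0))$ is invertible,
\[
h^2\big(h^{s-2}(h-f)^{r+2}-4q_1\big)=0 .
\]
Both $h$ and $f$ lie in the ideal $(q_1,q_2)$, so the second factor is nonzero. Hence $\vartheta_1\Phi=h=0$.
\end{proof}

\subsection{Invariants of fiber classes}

\begin{lem}\label{fiber}
For $i\ge1$ and $\gamma\in H^*(M;\Q)$,
\[
\sum_{k\ge0}z^{-k}\langle\delta,\delta,\gamma\psi^k\rangle_{i,0}=-(\delta,\delta)\int_M\gamma\,F^r\,\frac{z\,I_{i-1,0}(z)}{H+iz}.
\]
\end{lem}

\begin{proof}
Put $q_2=0$. Then $I=1+O(z^{-2})$, so $\tau=0$ and $\mathcal S1=I$. All curves now lie in fibers, so $\mathcal S(F^r)=F^rI$. Let $\xi=\delta*\delta$. By the topological recursion relation, the left side is the coefficient of $q_1^i$ in $(\mathcal S\xi,\gamma)$.

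We use complex degrees, so that $\deg q_1=c$. Since $n<2c$, we have $\xi=(\delta,\delta)[pt]+q_1\xi_1$ with $\xi_1\in H^{2r}(M;\Q)$. The product $H*\delta$ is a multiple of $\delta$, with a coefficient of degree $1<c$. So it vanishes, and $H*\xi=0$.

The lines through a general point of a smooth fiber are free, and they sweep out the tangent hyperplane section once. As $n+1<2c$, this gives $H*[pt]=q_1HF^r$. As $r+1<c$, we have $H*\xi_1=H\xi_1$. Thus $H\xi_1=-(\delta,\delta)HF^r$, and \eqref{HL} gives $\xi_1=-(\delta,\delta)F^r$. Now \eqref{qde} yields
\[
D_1\mathcal S\xi=zq_1\mathcal S\xi_1=-(\delta,\delta)\,zq_1F^rI .
\]
Comparing coefficients of $q_1^i$ proves the lemma.
\end{proof}

\section{Denominators: proof of Theorem \ref{B}}\label{denom}

\begin{lem}\label{pint}
If $j,d<p$, the descendant invariants of $M$ of degree $(j,d)$ with integral insertions lie in $\Z_{(p)}$.
\end{lem}

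\begin{proof}
An automorphism of a genus zero stable map which is the identity on all nonconstant components is trivial. So an automorphism of order $p$ either permutes $p$ nonconstant components, or exhibits one as a $p$-fold cover. Either case forces $j\ge p$ or $d\ge p$. Hence all isotropy groups of the moduli stack have order prime to $p$.

The virtual class is the intersection of a cone in a vector bundle over this stack with the zero section \cite{BF}. So the invariant is the integral over the cone of an integral cohomology class with compact support, namely the Thom class times the insertions. With coefficients in $\Z_{(p)}$, this class comes from the coarse space. The cone is an integral combination of irreducible substacks. Each of these counts as its coarse space divided by the order of its generic isotropy group, which is prime to $p$.
\end{proof}

\begin{prop}\label{cong}
If $p=cj-1$ is prime, then
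\[
\lambda_j\equiv-\sum_{i=1}^j\int_M\frac{F^r\,I_{i-1,0}(1)\,I_{j-i,p}(-1)}{H+i}\pmod{\Z_{(p)}} .
\]
\end{prop}

\begin{proof}
Let $\mathbf t_{j',d'}$ be the coefficient of $q_1^{j'}q_2^{d'}$ in $\mathbf t$. The term $zI_{j',d'}$ is homogeneous of degree $1-cj'+d'$, and it is divisible by $V^{r+2}$ when $d'>j'$. It follows that $\mathbf t_{j',d'}=0$ for $d'\le1$. The formula for $I$ also shows that $\mathbf t_{j',d'}$ is $p$-integral when $j',d'<p$. Note that $j<p$.

By Lemma \ref{vanish}, the coefficient of $q_1^jq_2^p$ in $\Phi$ is zero. Expand it. The term without insertions of $\mathbf t$ is $\lambda_j$. Next come the terms
\[
\langle\delta,\delta,\mathbf t_{j-i,p}(\psi)\rangle_{i,0}/(\delta,\delta),\qquad0\le i\le j .
\]
The one with $i=0$ vanishes, since $V\delta=0$. In each remaining term, the curve and all the insertions have both degrees less than $p$, and there are at most $p/2$ insertions of $\mathbf t$. For $p=2$ there is no such term. For odd $p$ these terms lie in $\Z_{(p)}$, by Lemma \ref{pint}.

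By Lemma \ref{fiber}, the term with $i\ge1$ is the coefficient of $z^0$ in
\[
\int_M\mathbf t_{j-i,p}(z)\cdot(-F^r)\,\frac{zI_{i-1,0}(z)}{H+iz}.
\]
The last factor has no positive powers of $z$, so we may replace $\mathbf t_{j-i,p}(z)$ by $-zI_{j-i,p}(-z)$. The integrand is then homogeneous of degree $n$. So the integral is independent of $z$, and we may put $z=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}{\rm(2)}]
Take $r=2$ and $s=p-1$, so that $n=p+3$ and $c=p+1$. Apply Proposition \ref{cong} with $j=1$. Because of the factor $F^2$ we may put $F=0$ elsewhere, and we obtain
\[
\lambda_1\equiv\frac{2}{(p!)^3}\cdot\Big(\text{coefficient of $H^{p+1}$ in }\frac{\prod_{k=0}^{p-1}(H+k)^4}{1+H}\Big)\pmod{\Z_{(p)}} .
\]
Modulo $p$ the numerator is $(H^p-H)^4$, which agrees with $H^4$ below degree $p+3$. So the coefficient is $1$ modulo $p$, and $\lambda_1$ has $p$-adic valuation $-3$. Now apply Proposition \ref{obs} and \eqref{lambda}.
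\end{proof}

\begin{proof}[Proof of Theorem \ref{B}{\rm(1)}]
Take $r=1$ and $s=2$, so that $n=4$ and $c=3$. Let $p=3m+2$ be prime and put $j=m+1$. The integrand in Proposition \ref{cong} is divisible by $FV^3$, whose integral is $2$. So we may put $H=F=0$ in the other factors. After shifting the index $i$ by one,
\begin{equation}\label{sum}
\lambda_j\equiv-\frac2{(p!)^2}\sum_{i=0}^m\frac{(2i)!}{(i+1)\,i!^5}\cdot\frac{(2m-2i)!\,(p-1-m+i)!^3}{(m-i)!^2}\pmod{\Z_{(p)}} .
\end{equation}
For $p=2$ this reads $\lambda_1\equiv-\frac12$, so $\lambda_1\notin\Z_{(2)}$.

Let $p$ be odd, so that $m=2\ell+1$. We show that the sum in \eqref{sum} is a $p$-adic unit. Wilson's theorem gives $(p-1-k)!\equiv(-1)^{k+1}/k!\pmod p$. So modulo $p$ the sum is
\[
\sum_{i=0}^m\frac{\theta_i}{i+1},\qquad\theta_i=(-1)^i\frac{(2i)!\,(2m-2i)!}{i!^5\,(m-i)!^5}=\theta_0\,\frac{(-m)_i^4\,(\frac12)_i}{i!^4\,(\frac12-m)_i},
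\]
where $(x)_i=x(x+1)\cdots(x+i-1)$. Since $\theta_{m-i}=-\theta_i$, pairing $i$ with $m-i$ turns this into $\theta_0\frac m{m+1}\Sigma$, with
\[
\Sigma=\sum_{i=0}^\ell\frac{m-2i}m\cdot\frac{(-m)_i^3\,(\frac12)_i\,(-m-1)_i}{i!^3\,(\frac12-m)_i\,(2)_i}.
\]
The factor $\theta_0\,m/(m+1)$ is a $p$-adic unit.

Dougall's summation \cite[Section 4.3]{Ba} states that, if $1+2A=B+C+D+E-\ell$ and $A'=1+A$, then
\begin{multline*}
\sum_{i=0}^\ell\frac{A+2i}A\cdot\frac{(A)_i(B)_i(C)_i(D)_i(E)_i(-\ell)_i}{i!\,(A'-B)_i(A'-C)_i(A'-D)_i(A'-E)_i(A'+\ell)_i}\\
=\frac{(A')_\ell(A'-B-C)_\ell(A'-B-D)_\ell(A'-C-D)_\ell}{(A'-B)_\ell(A'-C)_\ell(A'-D)_\ell(A'-B-C-D)_\ell}.
\end{multline*}
Take $A=B=C=-m$, $D=\frac12$ and $E=\frac m2$. Then $A'+\ell=-\ell$, so the factors $(-\ell)_i$ cancel. Since $3m\equiv-2\pmod p$, we have $E\equiv-m-1$ and $A'-E\equiv2$. So the left side is congruent to $\Sigma$, and
\[
\Sigma\equiv\frac{(1-m)_\ell\,(1+m)_\ell\,(\frac12)_\ell^2}{\ell!^2\,(\frac12-m)_\ell\,(\frac12+m)_\ell}\pmod p .
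\]
Each linear factor on the right is a nonzero integer of absolute value less than $p$, or half of one. So $\Sigma$ is a unit, and $\lambda_{(p+1)/3}$ has $p$-adic valuation $-2$.

By Proposition \ref{obs}, $A(L)$ has no $\Z_{(p)}$-form for any prime $p\equiv2\pmod3$. There are infinitely many such primes, so it has no $\Z[1/N]$-form.

Finally consider $L\times T^k\subset M\times T^{2k}$. The Gysin map is a tensor product of injective maps. The moduli spaces of spheres are those of $M$ multiplied by $T^{2k}$, so $GW(L\times T^k)=\pm\lambda\,PD[L\times T^k]$. Proposition \ref{obs} applies again.
\end{proof}

\begin{rem}\label{any}
In Theorem \ref{B}(1), no filtered $A_\infty$ algebra on a finitely generated free complex over $\Z[1/N]$, unital or not, becomes homotopy equivalent to $A(L)$ over $\Lambda^\Q$. Indeed, after inverting finitely many more primes, the cohomology of that complex is free and contains the unit. Transfer to cohomology and Lemma \ref{unit} would then produce a $\Z[1/N']$-form. This applies in particular to the algebra on the Morse complex constructed in \cite{R1}.
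\end{rem}

\end{document}
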